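\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conds}[thm]{Condition}
\newtheorem{situ}[thm]{Situation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathscr F}
\newcommand{\B}{\mathscr B}
\newcommand{\m}{\mathfrak m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}
\title[Fukaya category of flat $SO(3)$-connections]{The Fukaya category of the moduli space of flat $SO(3)$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Instanton Floer theory is expected to assign to a surface the Fukaya category of its moduli space of flat $SO(3)$-connections. We study this category for a surface with two components of arbitrary genera. We prove that it is split-generated by finitely many Lagrangian submanifolds coming from 3-manifolds, that it is smooth and proper, and that its Hochschild cohomology is the expected part of quantum cohomology. We then identify one of its direct summands with the Fukaya category of the surface itself, extending Smith's theorem from genus two to every genus. It follows that every pseudo-Anosov mapping class acts on the moduli space with positive topological entropy.
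\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge1$ with a marked point $*$, and put
\begin{equation}\label{Ng}
N_g=\Big\{(A_i,B_i)\in SU(2)^{2g}\ \Big|\ \prod_{i=1}^g[A_i,B_i]=-1\Big\}\Big/SU(2).
\end{equation}
This is the space of flat connections on the nontrivial $SO(3)$-bundle over $\Sigma_g$, modulo gauge transformations of determinant one. It is a monotone symplectic manifold of dimension $6g-6$, on which the mapping class group $\Mod(\Sigma_g,*)$ acts.

If an $SO(3)$-bundle over a compact oriented 3-manifold $H$ is nontrivial on every boundary component, then the number of these components is even. The basic case is $\partial H=\Sigma_g\sqcup-\Sigma_h$. After perturbation, the flat connections on $H$ then form an immersed Lagrangian submanifold $R(H)$ of
$$
R_{g,h}=N_g\times N_h^-.
$$
The space $N_1$ is a point, so $R_{g,1}=N_g$.

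In the program of Donaldson and Fukaya, described in \cite{Fu1}, the Fukaya category of $R_{g,h}$ is the invariant of the surface and $R(H)$ is an object of it. Gluing two 3-manifolds corresponds to taking morphisms. For embedded Lagrangian submanifolds the gluing statement is a theorem of Daemi, Fukaya and Lipyanskiy \cite{DFL}. The program thus reduces instanton Floer homology to a category, and leaves the question of what this category is. For a field theory one needs it to be finitely generated and dualizable, and one hopes that it contains nothing beyond what 3-manifolds provide.

Let $\F(R_{g,h})$ be the split-closed derived Fukaya category of monotone Lagrangian submanifolds of minimal Maslov number at least $3$. The coefficients are the complex Novikov field $\Lambda$. (See Section \ref{review} for the conventions.) Our first result is the following.

\begin{thm}\label{thmA}
Let $g,h\ge1$.
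\begin{enumerate}
\item $\F(R_{g,h})$ is split-generated by finitely many embedded Lagrangian submanifolds $R(H)$. Each $H$ is obtained by attaching $1$-handles to $\Sigma_r\times[0,1]$ for some $1\le r\le\min(g,h)$.
\item $\F(R_{g,h})$ is homologically smooth and proper.
\item Its Hochschild cohomology is isomorphic to the generalized $0$-eigenspace of quantum multiplication by $c_1$ on $QH^*(R_{g,h})$.
\end{enumerate}
\end{thm}

So there is one finite dimensional $A_\infty$ algebra over which every object is a perfect module, and every Floer homology group in $R_{g,h}$ is a derived tensor product over this algebra.

The category is a direct sum of pieces $\F(R_{g,h})_\lambda$. Here $\lambda$ runs over the common eigenvalues of quantum multiplication by $c_1$ on $N_g$ and on $N_h$. They satisfy $|\lambda|=8(r-1)$ with $1\le r\le\min(g,h)$. Our second result computes the pieces with $r=h=g-1$.

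A nonseparating simple closed curve $\gamma\subset\Sigma_g\setminus *$ determines a compression body, hence a Lagrangian submanifold $C_\gamma\subset R_{g,g-1}$. Let $S_\gamma$ be its component in $\F(R_{g,g-1})_\lambda$. Let $\F(\Sigma_g)$ be the split-closed derived Fukaya category of the closed surface.

\begin{thm}\label{thmB}
Let $g\ge2$ and $|\lambda|=8(g-2)$. After multiplying the operations $\m_k$ by $t^{k-2}$ for a constant $t\in\Lambda^\times$, there is an $A_\infty$ equivalence
$$
\F(R_{g,g-1})_\lambda\simeq\F(\Sigma_g).
$$
It sends $S_\gamma$ to the curve $\gamma$ with a rank one local system. In particular, if $\gamma$ and $\delta$ are not isotopic in $\Sigma_g$, then $\dim\Hom(S_\gamma,S_\delta)$ is their geometric intersection number $i(\gamma,\delta)$.
\end{thm}

The rescaling changes neither the morphism spaces nor the isomorphism classes of cones. Theorem \ref{thmB} has consequences for the single manifold $N_g$.

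\begin{cor}\label{corC}
\begin{enumerate}
\item Let $g\ge2$. Suppose that the image of $\phi\in\Mod(\Sigma_g,*)$ in $\Mod(\Sigma_g)$ is pseudo-Anosov with dilatation $\ell$. Then the action of $\phi$ on $N_g$ has topological entropy at least $\log\ell$. So does every symplectomorphism symplectically isotopic to it.
\item Let $g\ge3$. There is a homomorphism $\pi_0\operatorname{Symp}(N_g)\to\Mod(\Sigma_g)$ whose composition with the action of $\Mod(\Sigma_g,*)$ is the map forgetting $*$. In particular it is surjective.
\end{enumerate}
\end{cor}

For $g=2$, Theorem \ref{thmB} is Smith's theorem \cite{Sm}. His proof uses the description of $N_2$ as an intersection of two quadrics. Mu\~noz \cite{Mu1,Mu2} computed $QH^*(N_g)$, and its eigenspaces have the size of the cohomology of the symmetric products of $\Sigma_g$. This led to the expectation of a corresponding decomposition of the Fukaya category; see \cite{Sm} and Belmans--Galkin--Mukhopadhyay \cite{BGM1}. Theorem \ref{thmB} establishes the part corresponding to the first symmetric product. Daemi and Scaduto \cite{DS} proved by gauge theory that the mapping class group acts faithfully on $N_g$ up to symplectic isotopy, and Corollary \ref{corC} strengthens this. To our knowledge, Theorems \ref{thmA} and \ref{thmB} were not known for any $g\ge3$.

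We use several ideas of other authors. Seidel \cite{Se1} showed that a positive relation among Dehn twists gives split-generation, provided a certain count of holomorphic sections is nilpotent. Abouzaid--Smith \cite{AbS} and Smith \cite{Sm} applied this to the diagonal. We apply it to the fibered twists of Wehrheim--Woodward \cite{WW3}, by induction on the genus. The deformation theory in Section \ref{rigid} follows Seidel \cite{Se2} and Efimov \cite{Ef}. The identification of objects with curves uses a theorem of Auroux--Smith \cite{AuS}.

Two points are new. Lemma \ref{dichotomy} shows that the nilpotence in Seidel's argument is automatic as soon as a single cone is nonzero. Theorem \ref{rigidity} characterizes $\F(\Sigma_g)$ by the dimensions of a few morphism spaces, a finite symmetry, and the dimension of Hochschild cohomology. Together they allow us to determine the $A_\infty$ structure without counting any holomorphic curve in $N_g$ beyond those in Mu\~noz's computation.

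\section{Lagrangian correspondences between moduli spaces: review}\label{review}

All categories are $\Z_2$-graded and linear over $\Lambda$, which is algebraically closed of characteristic zero. $\Hom$ and $\End$ denote the total cohomology of morphism complexes. We write $K\sim K'$ if $K$ is isomorphic to $K'$ or $K'[1]$. For a set $\mathcal S$ of objects, $\langle\mathcal S\rangle$ is its closure under shifts, cones and direct summands.

\begin{situ}\label{situ}
Symplectic manifolds other than $\Sigma_g$ are closed, simply connected, spin and monotone, with one fixed monotonicity constant. Each carries a background class in $H^2(\,\cdot\,;\Z_2)$, which also twists the signs in its quantum product. A \emph{brane} is a closed connected monotone Lagrangian submanifold of minimal Maslov number at least $3$, with an orientation and a relative spin structure. By monotonicity we may count holomorphic curves without area weights, and we do so.
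\end{situ}

The branes that we construct are all simply connected. So their brane structures are unique up to shift.

Let $\F(X)$ be the split-closed triangulated envelope of the Fukaya category of $X$. It is a full subcategory of the category $\F^\#(X)$ defined in the same way from sequences of correspondences \cite{MWW}. We use the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item {\rm(\cite[\S2]{Sh}.)} $\F(X)$ is proper. It has a trace $\tr:\End(K)\to\Lambda$ of parity $\dim_{\mathbb C}X$, such that $\tr(ff')$ is a graded symmetric perfect pairing. Symplectomorphisms act on $\F(X)$ and preserve the trace. Hamiltonian isotopic branes are isomorphic.
\item {\rm(\cite[\S2]{Sh}, \cite{WW1}.)} The ring $QH^*(X)=\End(\Delta_X)$ acts centrally on $\F^\#(X)$, compatibly with Cartesian products. The class $c_1(X)$ acts by zero on every brane.
\item {\rm(\cite{WW1,MWW}.)} A brane $C\subset X'^-\times X$ defines an $A_\infty$ functor $\Phi_C:\F^\#(X')\to\F^\#(X)$. Up to shift, it is adjoint to the functor of the transpose $C^t$. If the geometric composition $C\circ L$ is transverse and embedded and is a brane, then $\Phi_C(L)\sim C\circ L$. The actions of $QH^*(X')$ on $L$ and of $QH^*(X)$ on $\Phi_C(L)$ correspond to their actions on $C$.
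\item {\rm(\cite{MWW}, \cite[\S7]{AbS}, \cite[\S3]{Sm}.)} The assignment $C\mapsto\Phi_C$ extends to an $A_\infty$ functor on $\F(X^-\times X)$. It sends $\Delta_X$ to the identity, and a product $L\times L'$ to $K\mapsto\Hom(L,K)\otimes L'$. It is fully faithful on products.
\item {\rm(\cite{WW3}.)} Let $C\subset X$ be a coisotropic submanifold which is an $S^3$-bundle over $X'$, with structure group $SO(4)$, and which is a brane in $X'^-\times X$. Let $\tau_C$ be the fibered Dehn twist. For every brane $L$ there is an exact triangle, up to shifts of its terms,
\begin{equation}\label{triangle}
\Phi_C\Phi_{C^t}(L)\longrightarrow L\longrightarrow\tau_C^{\kappa}(L)\longrightarrow .
\end{equation}
The sign $\kappa=\pm1$ depends only on conventions.
\end{enumerate}
\end{thm}

For an idempotent $e\in QH^*(X)$ we write $eK$ for the corresponding summand of $K$.

For $g\ge2$ the manifold $N_g$ is simply connected, and $c_1(N_g)$ is twice the generator of $H^2(N_g;\Z)=\Z$. The $N_g$ are as in Situation \ref{situ}; see \cite{WW2}.

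\begin{thm}[Mu\~noz \cite{Mu1,Mu2}; see also \cite{BGM1}]\label{munoz}
Quantum multiplication by $c_1$ on $QH^*(N_g)$ has $2g-1$ eigenvalues. They are $0$, and two eigenvalues of absolute value $8(r-1)$ for each $2\le r\le g$. Each generalized eigenspace is a local ring. If $|\lambda|=8(r-1)$, then it is isomorphic to $H^*(\operatorname{Sym}^{g-r}\Sigma_g)$ as a $\Z_2$-graded vector space.
\end{thm}

A nonzero background class changes the sign of the curves of odd degree. This multiplies the eigenvalues by $\sqrt{-1}$, so the statement holds for both background classes. Let $e_\lambda$ be the idempotent of the eigenvalue $\lambda$. We put $e_\lambda=0$ if $\lambda$ is not an eigenvalue.

Let $g\ge2$ and let $\gamma\subset\Sigma_g\setminus*$ be a nonseparating simple closed curve. Let $C^\pm_\gamma\subset N_g$ be the locus where the holonomy around $\gamma$ is $\pm1$, and put $C_\gamma=C_\gamma^-$. Choose generators in \eqref{Ng} so that this holonomy is $A_g$. Forgetting $B_g$ makes $C_\gamma^\pm$ an $S^3$-bundle over $N_{g-1}$, and so a Lagrangian submanifold of $R_{g,g-1}$. We call the identification of the base with $N_{g-1}$ a \emph{marking}. Two markings differ by a symplectomorphism of $N_{g-1}$.

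The Dehn twist $\tau_\gamma$ acts on $N_g$ as the fibered twist along $C_\gamma$, up to Hamiltonian isotopy. This is due to Callahan and Seidel; see \cite[\S3]{WW3}. Also, a character $\varepsilon\in H^1(\Sigma_g;\{\pm1\})$ acts symplectically on $N_g$ by multiplication. It preserves or exchanges $C_\gamma^+$ and $C_\gamma^-$ according to the sign $\varepsilon(\gamma)$.

For $g\ge3$, both maps from $C_\gamma$ to $N_g$ and $N_{g-1}$ are isomorphisms on $H^2$. For $g=2$ we have $C_\gamma=S^3$. So there are exactly two sequences of background classes on $N_2,N_3,\dots$ for which all the $C_\gamma$ are branes. We fix one of them. Theorem \ref{thmA} holds for either choice. In Theorem \ref{thmB} we take the sequence which vanishes on the given $N_g$.

\begin{lem}\label{compose}
\begin{enumerate}
\item If $\gamma$ and $\delta$ meet transversely in one point, then $C_\gamma^t\circ C_\delta$ is transverse and embedded. It is the graph of a symplectomorphism of $N_{g-1}$.
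\item Suppose that $\gamma$ and $\delta$ are disjoint and that their union does not separate. If $g=2$, then $C_\gamma$ and $C_\delta$ are disjoint in $N_2$. If $g\ge3$, then $C_\gamma^t\circ C_\delta$ is transverse and embedded, and equals a composition $C_{\delta'}\circ C_{\gamma'}^t$ through $N_{g-2}$.
\item $\Phi_{C_\gamma}$ commutes with the idempotents $e_\lambda$. Every eigenvalue for $N_{g-1}$ is one for $N_g$.
\end{enumerate}
\end{lem}

\begin{proof}
After a diffeomorphism, the holonomies around the two curves are $(A_g,B_g)$ in (1) and $(A_g,A_{g-1})$ in (2). The descriptions of the compositions follow from \eqref{Ng}. At a point where the two holonomies are central, the remaining commutators have product $-1$. The product of these commutators is therefore a submersion there, which gives transversality.

By Theorem \ref{known} (2), $c_1(N_g)$ and $c_1(N_{g-1})$ act in the same way on $C_\gamma$. This gives the first assertion of (3). By (1), $C_\gamma e_\lambda\neq0$ for every eigenvalue $\lambda$ of $N_{g-1}$. This gives the second.
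\end{proof}

By Theorem \ref{munoz}, the eigenvalues for $N_{g-1}$ are therefore exactly those for $N_g$ with $|\lambda|\le8(g-2)$. On $R_{g,h}$ we write $e_\lambda$ for $e_\lambda\otimes e_\lambda$. These idempotents add up to the projection onto the generalized $0$-eigenspace of $c_1(R_{g,h})$. Hence $\F(R_{g,h})$ is the direct sum of the categories $\F(R_{g,h})_\lambda=e_\lambda\F(R_{g,h})$.

We finally fix a system of curves. Put $n=2g+1$ and $\zeta=e^{2\pi\sqrt{-1}/n}$. Realize $\Sigma_g$ as the curve $y^2=x^n-1$, with $*$ the point at infinity. It has commuting automorphisms
$$
\rho(x,y)=(\zeta x,y),\qquad\iota(x,y)=(x,-y).
$$
For $i\in\Z_n$ let $a_i$ be the preimage of the segment from $\zeta^i$ to $\zeta^{i+1}$. Then $\rho a_i=a_{i+1}$ and $\iota a_i=a_i$. The curve $a_i$ meets each of $a_{i\pm1}$ once and misses the others. Any $2g$ of these curves form a basis of $H_1(\Sigma_g;\Z)$. In $\Mod(\Sigma_g,*)$ we have the chain relations \cite{FM}
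\begin{equation}\label{chain}
(\tau_{a_1}\cdots\tau_{a_{2g}})^{2g+1}=\iota,\qquad(\tau_{a_1}\cdots\tau_{a_{2g}})^{4g+2}=1.
\end{equation}
They also hold with the order of the factors reversed.

\section{Generation of the Fukaya category by 3-manifolds}\label{generation}

In this section we prove Theorem \ref{thmA}. We begin with an algebraic lemma.

\begin{lem}\label{dichotomy}
Let $G_0,\dots,G_m$ be nonzero objects of a split-closed triangulated category, with finite dimensional local graded endomorphism rings. Suppose that $G_m\sim G_0$ and that there are exact triangles
$$
D_k\longrightarrow G_{k-1}\overset{f_k}{\longrightarrow}G_k\longrightarrow D_k[1],\qquad k=1,\dots,m.
$$
If $D_1\ne0$, then $G_0\in\langle D_1,\dots,D_m\rangle$.
\end{lem}

\begin{proof}
Regard $f=f_m\cdots f_1$ as a homogeneous element of $\End(G_0)$. It is invertible or nilpotent. If it is invertible, then $f_1$ is a split monomorphism. Since $G_1$ is indecomposable, $f_1$ is an isomorphism, and this contradicts $D_1\ne0$.

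So $f^N=0$ for some $N$. By the octahedral axiom, the cone of $f^N$ lies in $\langle D_1,\dots,D_m\rangle$. This cone has $G_0$ as a summand.
\end{proof}

\begin{defn}
Put $\widehat C_\gamma=C_\gamma\times\Delta_{N_h}$. This is a correspondence from $R_{g-1,h}$ to $R_{g,h}$. There are similar correspondences for the second factor. A \emph{standard Lagrangian of type $r$} in $R_{g,h}$ is one obtained from $\Delta_{N_r}\subset R_{r,r}$ by composing with a sequence of these correspondences.
\end{defn}

Each composition takes the preimage under an $S^3$-bundle. So it is transverse and embedded, and the result is simply connected. Topologically it attaches a $1$-handle. A standard Lagrangian of type $r$ is therefore $R(H)$ for a 3-manifold $H$ as in Theorem \ref{thmA} (1), with a suitable bundle and identification of the boundary.

\begin{prop}\label{diagonal}
Let $X=R_{g,h}$ and let $\lambda$ be a common eigenvalue, with $|\lambda|=8(r-1)$. Then $e_\lambda\Delta_X$ is split-generated in $\F(X^-\times X)$ by finitely many products $L\times L'$ of standard Lagrangians of type $r$. If $h=r=g-1$, each $L'$ may be taken to be one of $C_{a_1},\dots,C_{a_{2g}}$.
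\end{prop}

\begin{proof}
Write $e=e_\lambda$ and let it act through the second factor of $X^-\times X$. The ring $\End(e\Delta_X)=e\,QH^*(X)$ is local by Theorem \ref{munoz}. We use induction on $g+h$.

Suppose first that $g=h=r$. Then $\End(e\Delta_X)=\Lambda$. For $L=\Delta_{N_r}$ we have
$$
\Hom(L\times L,e\Delta_X)\cong e\End(L)=e_\lambda QH^*(N_r)\ne0.
$$
Take a nonzero homogeneous element $f$ of this space. There is $f':e\Delta_X\to L\times L$ with $\tr(ff')\ne0$. Then $ff'$ is a nonzero scalar, so $e\Delta_X$ is a summand of $L\times L$ up to shift.

Now suppose that $g>r$; the case $h>r$ is the same. Put $X'=R_{g-1,h}$. By \eqref{chain} there is a sequence $\gamma_1,\dots,\gamma_m$ of curves among $a_1,\dots,a_{2g}$ such that the maps
$$
\phi_k=\tau_{\gamma_k}^\kappa\cdots\tau_{\gamma_1}^\kappa
$$
satisfy $\phi_m=\mathrm{id}$. We let them act on the first factor of $X$.

Apply \eqref{triangle} in $X^-\times X$, to the brane $\Delta_X$ and the twist $\mathrm{id}\times\tau_{\gamma_k}$. Then move the triangle by $\phi_{k-1}^{-1}\times\mathrm{id}$. Up to shifts we obtain triangles
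$$
D_k\longrightarrow\Gr(\phi_{k-1})\longrightarrow\Gr(\phi_k)\longrightarrow,
\qquad
D_k=\Phi_{\widehat C_{\delta_k}\times\widehat C_{\gamma_k}}(\Delta_{X'}),
$$
where $\delta_k=\phi_{k-1}^{-1}(\gamma_k)$ and $\Gr$ denotes the graph.

The objects $e\Gr(\phi_k)$ are images of $e\Delta_X$ under autoequivalences. So they are nonzero and have local endomorphism rings. We claim that $eD_1\neq0$. Choose a curve $\delta$ meeting $\gamma_1$ once. By Lemma \ref{compose} (1), the transpose of $\widehat C_\delta\times\widehat C_\delta$ takes $D_1$ to $\Delta_{X'}$. By Lemma \ref{compose} (3) it takes $eD_1$ to $e\Delta_{X'}$. This object is nonzero because $r\le g-1$.

Lemma \ref{dichotomy} now gives $e\Delta_X\in\langle eD_1,\dots,eD_m\rangle$. By induction, $e\Delta_{X'}$ is split-generated by finitely many products $L\times L'$ of standard Lagrangians of type $r$. The functors are exact, so $eD_k$ is split-generated by the products
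$$
(\widehat C_{\delta_k}\circ L)\times(\widehat C_{\gamma_k}\circ L').
$$
These are again products of standard Lagrangians of type $r$. If $h=r=g-1$, then $L'=\Delta_{N_r}$ and the second factor is $C_{\gamma_k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\mathscr A$ be the full subcategory on the finitely many Lagrangians of Proposition \ref{diagonal}, for all $\lambda$. Put $e_\bullet=\sum_\lambda e_\lambda$. The functor of $e_\bullet\Delta_X$ is the identity on $\F(X)$. By Theorem \ref{known} (4), it is split-generated by functors $K\mapsto\Hom(L,K)\otimes L'$ with $L,L'\in\mathscr A$.

Evaluating at a brane $K$ gives $K\in\langle\mathscr A\rangle$, which is (1). Restricting to $\mathscr A$ shows that the diagonal bimodule is split-generated by products of Yoneda modules. This is smoothness, so (2) holds.

The functor in Theorem \ref{known} (4) is fully faithful on the products $L\times L'$. Hence it is fully faithful on the category which they split-generate, and this contains $e_\bullet\Delta_X$. Therefore
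$$
e_\bullet QH^*(X)=\End(e_\bullet\Delta_X)\cong HH^*(\mathscr A)=HH^*(\F(X)).\qedhere
$$
\end{proof}

The same argument applies to each $\lambda$ separately. It gives the following.

\begin{cor}\label{summands}
\begin{enumerate}
\item If $|\lambda|=8(r-1)$, then $\F(R_{r,r})_\lambda$ is split-generated by $e_\lambda\Delta_{N_r}$, whose endomorphism ring is $\Lambda$. So every object is a direct sum of shifts of this one.
\item If $|\lambda|=8(g-2)$, then $\F(R_{g,g-1})_\lambda$ is split-generated by the objects $e_\lambda C_{a_i}$. The even part of its Hochschild cohomology has dimension $2$.
\end{enumerate}
\end{cor}

\section{An algebraic characterization of the Fukaya category of a surface}\label{rigid}

In this section $n\ge5$ is odd, and $\B$ is a proper, split-closed, triangulated $A_\infty$ category. For $t\in\Lambda^\times$, let $\B^t$ be $\B$ with the operations $t^{k-2}\m_k$. Dividing the differential of a twisted complex by $t$ shows that this rescaling commutes with passing to the split-closed triangulated envelope.

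\begin{conds}\label{cond}
\begin{enumerate}
\item $\B$ has an odd trace, with the properties in Theorem \ref{known} (1).
\item We are given $A_\infty$ autoequivalences $\rho,\iota$ and objects $E_0^+,E_0^-,L_0$. The autoequivalences induce a trace preserving action of $\Z_n\times\Z_2$ on the cohomology of a full subcategory containing these objects. We put $E_i^\pm=\rho^iE_0^\pm$ and $L_i=\rho^iL_0$.
\item For each sign, $\Hom(E_i^\pm,E_j^\pm)$ has dimension $2$ if $j=i$, dimension $1$ if $j=i\pm1$, and is zero otherwise. The space $\Hom(E_0^\pm,E_1^\pm)$ is even. Moreover $\Hom(E_0^+,E_j^-)=0$ for $j=0,2$.
\item For each sign, the cone of a nonzero morphism $E_0^\pm\to E_1^\pm$ is isomorphic to $L_0$.
\item $\iota E_0^\pm\cong E_0^\pm[1]$.
\item The objects $E_i^-$ split-generate $\B$, and $\dim HH^{\rm even}(\B)\le2$.
\end{enumerate}
\end{conds}

\begin{thm}\label{rigidity}
If $\B$ and $\B'$ satisfy Condition \ref{cond} with the same $n$, then $\B^t\simeq\B'$ for some $t\in\Lambda^\times$.
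\end{thm}

The proof occupies the rest of this section.

\subsection{Making the symmetry strict}

By (4) and (5), $\iota K\cong K[1]$ for each $K$ among the $E_i^\pm$ and $L_i$. Choose odd isomorphisms $o_K:\iota K\to K$ compatible with $\rho$. All these objects have even endomorphism ring $\Lambda$. (For $L_i$ this follows from Lemma \ref{exterior} below, whose computation of dimensions uses only $\rho$.) So we can scale $o_K$ to satisfy $o_K\,\iota(o_K)=1$. Then
$$
\theta(f)=(-1)^{|f|}o_{K'}\,\iota(f)\,o_K^{-1},\qquad f\in\Hom(K,K'),
$$
is an involution which fixes the objects and commutes with $\rho$. It is induced by $\iota$ followed by the shift. The trace is odd and graded symmetric, so
\begin{equation}\label{antitrace}
\tr(\theta f)=-\tr(f).
\end{equation}

Take a minimal model of the full subcategory on these $3n$ objects. Its group of $A_\infty$ automorphisms is pro-algebraic, and the kernel of the map to the linear part is pro-unipotent. In characteristic zero, the finite cyclic group generated by $\rho\theta$ therefore lifts. The lifted action can be linearized by averaging. So we may assume that $\rho$ and $\theta$ act strictly, without changing their action on cohomology. They then act strictly on the dg category of modules, where we form cones.

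Pass to the orbit category of $\rho$. Its morphism complex from $K$ to $K'$ is the sum over $k\in\Z_n$ of the complexes from $\rho^kK$ to $K'$. We call $k$ the \emph{weight}. Let $R$ be the endomorphism dg algebra of $L_0$ in the orbit category. Together with its weights, it determines the full subcategory on the $L_i$. The group $\Gamma=\mu_n\times\{1,\theta\}$ acts on $R$, where $\mu_n$ acts through the weights.

\subsection{The cohomology algebra and a Massey product}

\begin{lem}\label{exterior}
\begin{enumerate}
\item $H(R)$ is an exterior algebra on odd classes $p^+,p^-,\nu$ of weights $1,1,-2$.
\item In a minimal model, the scalar component of $\m_3(\xi,\xi,\xi)$ at $\xi=x_1p^++x_2p^-+z\nu$ is $z(c_1x_1^2+c_2x_2^2)$, with $c_1c_2\neq0$.
\item $\theta$ fixes $\nu$ and has opposite eigenvalues on $p^+$ and $p^-$.
\item The objects $L_i$ split-generate $\B$.
\end{enumerate}
\end{lem}

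\begin{proof}
Fix a sign and omit it from the notation. In the orbit category, $E=E_0$ has an even closed endomorphism $u$ of weight $-1$ and an odd one $v$ of weight $1$, representing the generators. The trace is perfect, graded symmetric and $\rho$-invariant. Hence $[uv]=[vu]\neq0$, and $1,u,v,uv$ is a basis of cohomology. In particular, the endomorphism complex of $E$ is acyclic in every weight other than $0,\pm1$.

Represent $L=L_0$ as the cone of $u$. It has structure maps
$$
j,\sigma:E\to L,\qquad\pi,r:L\to E.
$$
Here $j,r$ are even, of weights $1,-1$, and $\sigma,\pi$ are odd, of weight $0$. They satisfy
\begin{gather*}
\pi\sigma=1,\quad rj=1,\quad\pi j=0,\quad r\sigma=0,\quad\sigma\pi+jr=1,\\
dj=0,\quad d\pi=0,\quad d\sigma=ju,\quad dr=-u\pi.
\end{gather*}
Every endomorphism of $L$ is a sum of terms $\sigma fr$, $jfr$, $\sigma f\pi$, $jf\pi$ with $f:E\to E$. These four types give a filtration. Its first page is the Koszul complex of the pair $(u,u)$ on the cohomology of the endomorphisms of $E$. That cohomology is free of rank two over $\Lambda[u]/(u^2)$. Hence $\dim H(R)\le8$.

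\smallskip
\emph{Classes of weight $1$ and $2$.} Choose $f_0$ with $df_0=uv-vu$. The elements
$$
p=j\pi,\qquad q=jvr-\sigma v\pi+jf_0\pi,\qquad w=jv\pi
$$
are closed, and
\begin{equation}\label{pq}
p^2=0,\qquad qp=w=-pq.
\end{equation}
In weight $2$, the terms of type $jf\pi$ form the only piece of the filtration which is not acyclic. So $w$ spans the cohomology in weight $2$ and is nonzero. By \eqref{pq}, $p$ and $q$ are linearly independent in cohomology.

By duality, the weights $0,\pm1,\pm2$ carry cohomology of dimensions at least $2,2,2,1,1$. These add up to $8$. So they are the exact dimensions, and there is no other cohomology. The even classes have weights $0,-1,2$, and the odd classes have weights $0,1,-2$.

\smallskip
\emph{The class of weight $-2$.} In weight $-2$ the terms of type $\sigma fr$ form the only piece which is not acyclic. So the cohomology is spanned by a cocycle
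$$
\nu=\sigma ur+jf_1r+\sigma f_2\pi+jf_3\pi.
$$
By duality $\tr(w\nu)\ne0$. We have $d(\sigma r)=jur+\sigma u\pi$, and therefore
$$
p\nu+\nu p-d(\sigma r)=j(f_1+f_2)\pi.
$$
The element $f_1+f_2$ is closed of weight $-2$, so it is exact. Thus $p\nu+\nu p=d\Xi$ with $\Xi=\sigma r+jf_4\pi$. We obtain
\begin{equation}\label{massey}
p\,\Xi+\Xi\,p=jr+\sigma\pi=1.
\end{equation}

\smallskip
\emph{Comparing the two signs.} We get classes $p^+,p^-\in H(R)$. The class $p^\pm$ is the composition $L_1\to E_1^\pm[1]\to L_0[1]$. By the octahedral axiom its cone is an extension of shifts of $E_0^\pm$ and $E_2^\pm$. By Condition \ref{cond} (3) it is their direct sum. Applying $\rho$ proves (4).

The two cones are not isomorphic, since $E_0^+$ is orthogonal to $E_0^-$ and $E_2^-$. So $p^+$ and $p^-$ form a basis of the weight one part. By \eqref{pq}, each has square zero, they anticommute, and their product is nonzero. Each anticommutes with $\nu$. Also $\nu^2=0$ in cohomology, because $-4\notin\{0,-1,2\}$ modulo $n$. We get a homomorphism from the exterior algebra to $H(R)$, which is nonzero on $p^+p^-\nu$. It is injective, hence bijective. This proves (1).

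\smallskip
\emph{The cubic form.} Let $\xi$ be an odd cocycle and write $\xi^2=d\Xi_\xi$. Since $H(R)$ is graded commutative, the class of $\xi\,\Xi_\xi+\Xi_\xi\,\xi$ is independent of the choice. Up to a universal sign it equals $\m_3(\xi,\xi,\xi)$. Take $\xi=xp+z\nu$ and $\Xi_\xi=xz\,\Xi+z^2\Xi'$, where $d\Xi'=\nu^2$. By \eqref{massey}, the coefficient of $x^2z$ is nonzero. So the cubic form in (2) contains both $x_1^2z$ and $x_2^2z$.

The cubic form is $\Gamma$-invariant. As $n\ge5$ is odd, invariance under $\mu_n$ says that it is $z$ times a quadratic form in $x_1,x_2$. The involution $\theta$ preserves the line of $p^\pm$, because $j$ and $\pi$ span the one dimensional spaces $\Hom(E_1^\pm,L_0)$ and $\Hom(L_0,E_0^\pm)$. Invariance of the term $x_1^2z$ gives $\theta\nu=\nu$. By \eqref{antitrace}, $\theta$ negates $p^+p^-\nu$. This proves (3), and excludes the term $x_1x_2z$.
\end{proof}

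\subsection{Deformations of the exterior algebra}

Let $V$ be the span of $p^+,p^-,\nu$. Let $\mathcal O=\Lambda[[x_1,x_2,z]]$, with maximal ideal $\mathfrak n$. A minimal model of $R$ is a $\Gamma$-equivariant $A_\infty$ structure on $\bigwedge V$.

We apply Kontsevich's formality theorem \cite{Ko} as in \cite{Se2,Ef}. It gives a $GL(V)$-equivariant $L_\infty$ quasi-isomorphism from the polyvector fields $\mathcal O\otimes\bigwedge V$ to the Hochschild complex of $\bigwedge V$. Coefficients of polynomial degree $i$ correspond to cochains with $i$ inputs.

Unfold the $\Z_2$-grading to a periodic grading $d$. Then $i-1-d$ is additive under the brackets and under all components of the quasi-isomorphism. The part where $i-1-d\ge1$ is pro-nilpotent, so Maurer--Cartan theory applies to it. We obtain the following facts.
\begin{enumerate}
\item[(a)] The structure corresponds to a $\Gamma$-invariant pair of a function $W$ and a bivector field $\eta$, vanishing to order at least $3$, with $[W,\eta]=0$ and $[\eta,\eta]=0$.
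\item[(b)] Acting on $W+\eta$ by exponentials of invariant vector fields and trivector fields, vanishing to order at least $2$, gives an equivariantly isomorphic structure.
\item[(c)] The cubic part of $W$ is a nonzero multiple of the form in Lemma \ref{exterior} (2).
\item[(d)] The Hochschild cohomology of $R$ in weight zero is the cohomology of $[W+\eta,\,\cdot\,]$ on the $\mu_n$-invariant polyvector fields.
\item[(e)] Rescaling the operations by $t^{k-2}$ replaces $W(\xi)$ by $t^{-2}W(t\xi)$, and changes $\eta$ in the same way.
\end{enumerate}

The space in (d) is the $\rho$-invariant part of the Hochschild cohomology of the full subcategory on the $L_i$. By Lemma \ref{exterior} (4) it is a direct summand of $HH^*(\B)$. So its even part has dimension at most $2$.

\begin{lem}\label{normal}
After rescaling the operations, the operations in (b), and a $\mu_n$-equivariant linear change of coordinates, we have $\eta=0$ and $W=xyz+x^n+y^n+z^n$.
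\end{lem}

\begin{proof}
By Lemma \ref{exterior}, there are linear coordinates $x,y$ in place of $x_1,x_2$ such that $\theta$ exchanges $x$ and $y$ and the cubic part of $W$ is $xyz$.

The partial derivatives of $W$ have leading terms $yz,xz,xy$, so they have no common factor. Their Koszul complex is thus exact at the bivector fields. Hence $\eta=[W,\omega]$ for a unique trivector field $\omega$. It is invariant and vanishes at the origin, so it vanishes to order at least $3$. There are no $4$-vector fields, so the exponential of $\pm\omega$ takes $W+\eta$ to $W$. From now on $\eta=0$.

Let $J$ be the Jacobian ideal of $W$. By (d),
\begin{equation}\label{jac}
\dim(\mathcal O/J)^{\mu_n}\le2.
\end{equation}

A monomial involving two different variables is divisible by one of $yz,xz,xy$. So we can remove all such monomials of degree at least $4$, degree by degree, by coordinate changes tangent to the identity. We make these changes equivariant by averaging. This gives
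$$
W=xyz+F(x)+F(y)+G(z),\qquad F=c\,x^n+O(x^{2n}),\quad G=c'z^n+O(z^{2n}),
$$
where $F$ and $G$ are power series in the $n$-th powers.

We claim that $cc'\ne0$. An invariant element of $J$ has the form $P_1W_x+P_2W_y+P_3W_z$, where the $P_i$ have no constant term. Its coefficients of $xyz,x^n,y^n,z^n$ depend linearly on the three numbers
$$
\partial_xP_1(0),\qquad\partial_yP_2(0),\qquad\partial_zP_3(0).
$$
If $c=0$, the same holds for the coefficient of $x^{2n}$. If $c'=0$, it holds for the coefficient of $z^{2n}$. In either case five monomials are subject to at most three relations. Together with the constant $1$, they span at least three dimensions of $(\mathcal O/J)^{\mu_n}$. This contradicts \eqref{jac}.

Put $W_0=xyz+c(x^n+y^n)+c'z^n$, with Jacobian ideal $J_0$. We show that
\begin{equation}\label{determinacy}
\mathfrak n^{n+1}\subset\mathfrak n^2J_0.
\end{equation}
By Nakayama's lemma we may work modulo $\mathfrak n^{n+2}$. For a monomial $M$ of degree $n-1$ we have
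$$
yzM=M\,\partial_xW_0-nc\,x^{n-1}M,
$$
and the last term has degree $2n-2\geq n+2$. This and its two analogues handle the monomials involving two variables. Modulo $\mathfrak n^2J_0$ we also have
$$
nc\,x^{n+1}\equiv-x^2yz\equiv nc'\,xz^n.
$$
The same computation applies to $y^{n+1}$ and $z^{n+1}$. This proves \eqref{determinacy}.

Suppose that $W-W_0$ has order $k\ge2n$. By \eqref{determinacy} it is the derivative of $W_0$ along an invariant vector field of order at least $k-n+1$. Subtract this vector field from the coordinates. The new difference has order at least $\min(2k-2n+3,\,2k-n)>k$. Repeating, we reach $W=W_0$.

Finally replace $W(x,y,z)$ by $t^{-2}W(sx,sy,s'z)$. By (e) this is a rescaling followed by a linear change. The three coefficients are multiplied by $t^{-2}s^2s'$, $t^{-2}s^n$ and $t^{-2}s'^n$. The determinant of the matrix of exponents is $\pm2n(n-3)\ne0$. Since $\Lambda$ is algebraically closed, we can make all three coefficients equal to $1$.
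\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
By Lemma \ref{normal}, the algebras $R$ for $\B$ and $\B'$ become quasi-isomorphic after rescaling, compatibly with the weights. So the full subcategories on the objects $L_i$ become equivalent. They split-generate by Lemma \ref{exterior} (4).
\end{proof}

\section{The surface as a summand of the moduli space}\label{summand}

Let $g\ge2$ and $|\lambda|=8(g-2)$. Put
$$
e=e_\lambda,\qquad\B=\F(R_{g,g-1})_\lambda,\qquad S_\gamma=eC_\gamma.
$$
The complex dimension $6g-9$ of $R_{g,g-1}$ is odd, so $\B$ has an odd trace. The symplectomorphisms of $N_g$ act on $\B$ through the first factor. We write $\chi(K,K')$ for the Euler characteristic of $\Hom(K,K')$. It is skew-symmetric.

\begin{lem}\label{curves}
\begin{enumerate}
\item Up to shift, $S_\gamma$ is independent of the marking. Moreover $\phi S_\gamma\sim S_{\phi\gamma}$ for $\phi\in\Mod(\Sigma_g,*)$.
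\item If $\gamma$ and $\delta$ are disjoint and their union does not separate, then $\Hom(S_\gamma,S_\delta)=0$.
\item If they meet once, then $\dim\Hom(S_\gamma,S_\delta)=1$. The cone of a nonzero element of this space is $S_{\tau_\gamma^\kappa\delta}$, up to shift.
\item $\dim\End(S_\gamma)=2$.
\end{enumerate}
\end{lem}

\begin{proof}
For a symplectomorphism $\psi$ of $N_{g-1}$, the object $e\Gr(\psi)$ has endomorphism ring $\Lambda$. By Corollary \ref{summands} (1) it is a shift of $e\Delta_{N_{g-1}}$. Composing with $C_\gamma$ proves (1).

By adjunction, $\Hom(S_\gamma,S_\delta)$ is a shift of $\Hom(e\Delta_{N_{g-1}},C_\gamma^t\circ C_\delta)$. In case (2) the composition is empty or factors through $N_{g-2}$, for which $\lambda$ is not an eigenvalue. So its $e$-component vanishes. In case (3) the composition is a graph, so the dimension is $1$.

In case (3), the triangle \eqref{triangle} becomes $S_\gamma\to S_\delta\to S_{\tau_\gamma^\kappa\delta}\to$, up to shifts. Both $\delta$ and $\tau_\gamma^\kappa\delta$ meet $\gamma$ once. Applying $\Hom(S_\gamma,\,\cdot\,)$ gives $\dim\End(S_\gamma)\le2$. The odd trace gives equality, with even part $\Lambda$. This proves (4). In particular $S_{\tau_\gamma^\kappa\delta}$ is indecomposable. So the first arrow of the triangle is nonzero, which completes (3).
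\end{proof}

\begin{prop}\label{verify}
$\B$ satisfies Condition \ref{cond} with $n=2g+1$.
\end{prop}

\begin{proof}
The maps $\rho$ and $\iota$ generate an action of $\Z_n\times\Z_2$ on $N_g$. The background class of $N_g$ is zero, so this group acts on branes by push-forward. Put $E_0^\pm=eC_{a_0}^\pm$. The spaces $\Hom(E_0^-,E_1^-)$ and $\Hom(E_1^-,E_0^-)$ have opposite parities. Replacing $\rho$ by $\rho^{-1}$ and renumbering if necessary, we assume that the first is even. Let $L_0$ be the shift of $S_{\tau_{a_0}^\kappa a_1}$ which is the cone of $E_0^-\to E_1^-$.

Items (1) and (2) of the condition are clear. Item (6) is Corollary \ref{summands} (2).

A character $\varepsilon$ can take any prescribed values on two of the curves $a_i$. So the dimensions in item (3) follow from Lemma \ref{curves} by applying characters. The one exception is $\Hom(E_0^+,E_0^-)$, which vanishes because $C_{a_0}^+$ and $C_{a_0}^-$ are disjoint.

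Take $\varepsilon$ with $\varepsilon(a_0)=\varepsilon(a_1)=-1$. It is trivial on $\tau_{a_0}^\kappa a_1$, so $\varepsilon L_0\sim L_0$. It takes $E_i^-$ to a shift of $E_i^+$ for $i=0,1$. So the cone of a nonzero morphism $E_0^+\to E_1^+$ is also a shift of $L_0$. For either sign, expanding the cones gives
$$
\chi(L_1,L_0)=-2\chi(E_0^\pm,E_1^\pm).
$$
Hence $\Hom(E_0^+,E_1^+)$ is even too. After shifting $E_0^+$ if necessary, items (3) and (4) hold.

It remains to prove item (5). By Lemma \ref{curves} (1), $\iota S_{a_i}\sim S_{a_i}$. We determine the shift in the Grothendieck group modulo the radical of $\chi$. The classes $s_i$ of $S_{a_i}$, for $1\le i\le2g$, span a copy of the intersection lattice $H_1(\Sigma_g;\Z)$. Put
$$
T_i(x)=x-\chi(s_i,x)s_i.
$$
By Lemma \ref{curves}, $\tau_{a_i}^\kappa s_j=\pm T_i(s_j)$ for all $j$. Both maps preserve $\chi$ and the chain of curves is connected, so the sign is independent of $j$. It is the sign by which $\tau_{a_i}$ acts on $s_i$. The twists are conjugate, so it is also independent of $i$.

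The first word in \eqref{chain} has an even number of letters. So $\iota$ acts as the corresponding product of transvections, which is $-1$ as on $H_1(\Sigma_g;\Z)$. Thus $\iota S_{a_1}\cong S_{a_1}[1]$. Since $\iota$ commutes with $\rho$ and with the characters, item (5) follows.
\end{proof}

We next recall the results on the surface which we need. We use the $\Z_2$-graded category $\F(\Sigma_g)$ over $\Lambda$ of Auroux--Smith. It contains the oriented essential simple closed curves with unitary rank one local systems. Item (2) below builds on \cite{Se2,Ef}.

\begin{thm}[\cite{AuS}]\label{surface}
Let $g\geq2$.
\begin{enumerate}
\item For two nonisotopic curves, the dimension of $\Hom$ is their geometric intersection number. If $\gamma$ and $\delta$ meet once, the cone of a nonzero morphism $\gamma\to\delta$ is $\tau_\gamma^{\kappa'}\delta$ with a local system. Here $\kappa'=\pm1$ is fixed by the orientation of $\Sigma_g$.
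\item The curves $a_1,\dots,a_{2g}$ split-generate $\F(\Sigma_g)$, and $HH^*(\F(\Sigma_g))\cong H^*(\Sigma_g;\Lambda)$.
\item Let $K$ be an object with $\End(K)\cong H^*(S^1;\Lambda)$ and nonzero Chern character. Then $K$ is isomorphic to a simple closed curve with a rank one local system.
\item There is a homomorphism from the group of autoequivalences of $\F(\Sigma_g)$ to $\Mod(\Sigma_g)$, which describes their action on the curves underlying the objects in (3).
\end{enumerate}
\end{thm}

We orient $\Sigma_g$ in the definition of $\F(\Sigma_g)$ so that $\kappa'=\kappa$. We choose the area form to be invariant under $\rho$ and $\iota$.

\begin{lem}\label{verifysurface}
$\F(\Sigma_g)$ satisfies Condition \ref{cond} with $n=2g+1$.
\end{lem}

\begin{proof}
Let $E_0^\pm$ be the curve $a_0$ with the local system of holonomy $\pm1$. Choose the direction of $\rho$ so that $\Hom(E_0^-,E_1^-)$ is even. The trace comes from Poincar\'e duality on curves. Items (3) and (6) follow from Theorem \ref{surface} and the fact that $a_0$ with two different holonomies has vanishing Floer homology.

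Tensoring with a local system $\varepsilon$ on $\Sigma_g$ with $\varepsilon(a_0)=\varepsilon(a_1)=-1$ exchanges the two cones in item (4). It fixes each of them, so item (4) holds. Finally $\iota$ reverses the orientation of $a_0$ and preserves the holonomies $\pm1$. This is item (5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Theorem \ref{rigidity}, Proposition \ref{verify} and Lemma \ref{verifysurface} give an equivalence $\Psi:\B^t\to\F(\Sigma_g)$. It remains to identify the objects $\Psi S_\gamma$.

By Lemma \ref{curves}, each $\Psi S_\gamma$ has the endomorphisms of a circle, and has Euler pairing $\pm1$ with another object. So its Chern character is nonzero. By Theorem \ref{surface} (3) it is a nonseparating curve $f(\gamma)$ with a local system.

By Lemma \ref{curves} (2), (3), the curves $f(a_1),\dots,f(a_{2g})$ have the intersection numbers of a chain. Any two chains of length $2g$ differ by a mapping class \cite{FM}. Composing $\Psi$ with an area preserving diffeomorphism, we may assume that $f(a_i)=a_i$ for $1\le i\le2g$.

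Let $a_*$ be a boundary component of a regular neighborhood of $a_1\cup a_2\cup a_3$. It meets $a_4$ once and misses the other curves of the chain. The curve $f(a_*)$ has the same intersection numbers with the chain. The complement of a neighborhood of $\bigcup_{i\ne4}a_i$ is a pair of pants if $g\ge3$, and an annulus if $g=2$. Its nonseparating boundary curves are $a_*$ and $\iota a_*$. So $f(a_*)$ is one of these. Composing $\Psi$ with $\iota$ if necessary, we may assume that $f(a_*)=a_*$.

Let $\mathcal X$ be the set of curves $\gamma$ with $f(\gamma)$ isotopic to $\gamma$ in $\Sigma_g$. Suppose that $\gamma,\delta\in\mathcal X$ meet once. Since $\Psi$ preserves cones, $\tau_\gamma^\kappa\delta$ lies in $\mathcal X$. So does $\tau_\gamma^{-\kappa}\delta=\tau_\delta^\kappa\gamma$.

Put $\mathcal H=\{a_*,a_1,\dots,a_{2g}\}$. Any two of its members meet at most once, and their twists generate $\Mod(\Sigma_g,*)$ by Humphries' theorem \cite{FM}. If $\phi\mathcal H\subset\mathcal X$ and $\gamma\in\mathcal H$, then
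$$
\phi\,\tau_\gamma^{\pm1}\mathcal H=\tau_{\phi\gamma}^{\pm1}(\phi\mathcal H)\subset\mathcal X.
$$
Hence $\phi\mathcal H\subset\mathcal X$ for every $\phi$, and $\mathcal X$ contains all nonseparating curves. The last assertion of the theorem follows from Theorem \ref{surface} (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
(1) Let $\psi$ be symplectically isotopic to the action of $\phi$. Since $N_g$ is simply connected, the isotopy is Hamiltonian. Put $\widetilde\psi=\psi\times\mathrm{id}$ on $R_{g,g-1}$. It has the same entropy as $\psi$. Fix a nonseparating curve $\gamma$. By Theorem \ref{thmB} and Thurston's theory \cite{FM}, for large $k$
$$
\dim HF(C_\gamma,\widetilde\psi^kC_\gamma)\ge\dim\Hom(S_\gamma,S_{\phi^k\gamma})=i(\gamma,\phi^k\gamma)\ge c\,\ell^k
$$
with $c>0$.

We convert this into volume growth as in \cite{CGG}. Choose Hamiltonian diffeomorphisms $\varphi_s$, parametrized by a closed ball $B$, such that $(s,x)\mapsto\varphi_s(x)$ is a submersion from $B\times C_\gamma$ to $R_{g,g-1}$. Flows of Hamiltonian vector fields spanning every tangent space give such a family.

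For almost every $s$, the submanifolds $\varphi_sC_\gamma$ and $\widetilde\psi^kC_\gamma$ are transverse, and so meet in at least $c\,\ell^k$ points. By the coarea formula, the integral of this number over $B$ is at most $c'\operatorname{vol}(\widetilde\psi^kC_\gamma)$, with $c'$ independent of $k$. So the volume grows at exponential rate at least $\log\ell$. By Yomdin's theorem \cite{Yo}, this rate is a lower bound for the entropy.

(2) A symplectomorphism of $N_g$ preserves $c_1$, and hence $e_\lambda$. So it acts on $\B$, and through $\Psi$ on $\F(\Sigma_g)$. Theorem \ref{surface} (4) assigns a mapping class to it, and this assignment is a homomorphism.

For $g\ge3$, a mapping class is determined by its action on nonseparating curves. A symplectomorphism isotopic to the identity fixes each $S_\gamma$, so it maps to the identity. The action of $\phi\in\Mod(\Sigma_g,*)$ sends $S_\gamma$ to $S_{\phi\gamma}$, so it maps to the image of $\phi$.
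\end{proof}

\section{Concluding remarks}

\subsection{The remaining summands}
Theorem \ref{thmA} covers every eigenvalue. Corollary \ref{summands} (1) and Theorem \ref{thmB} identify the summand only when $\{g,h\}$ is $\{r\}$ or $\{r,r+1\}$. In general Theorems \ref{thmA} and \ref{munoz} show that the Hochschild cohomology of $\F(R_{g,h})_\lambda$ has the size of
$$
H^*(\operatorname{Sym}^{g-r}\Sigma_g\times\operatorname{Sym}^{h-r}\Sigma_h).
$$
One expects the summand to be a Fukaya category of this product. We do not prove this.

\subsection{Lagrangians of minimal Maslov number two}
We have worked with branes which bound no disks of Maslov index two, since these are the ones that 3-manifolds produce. For a connected surface, Theorem \ref{thmA} thus concerns the eigenvalue $0$ of $N_g$. The other eigenvalues of $N_g$ appear through the second component of the surface.

To see them in $N_g$ alone one needs curved objects, such as the tori of \cite{BGM2}. We expect Theorem \ref{thmB} to hold in that setting as well, with a Clifford algebra factor when $g$ is odd and the trace of $N_g$ is even. We have not carried this out.

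\subsection{Coefficients and gauge theory}
The theory in \cite{Fu1} has $\Z_2$ coefficients. Characteristic zero is used here to separate the eigenvalues and to apply the formality theorem. Lemma \ref{dichotomy} holds over any field.

Our proofs make no use of a comparison with instantons. For the program of \cite{Fu1}, they show that the category assigned to a surface with two components is smooth and proper, and is generated by the objects assigned to finitely many 3-manifolds.

\end{document}
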